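\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{expl}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\dv}{\operatorname{div}}
\newenvironment{proof}{\noindent{\it Proof}. }{\hfill$\Box$\medskip}

\title{\bf Zero-Entropy Transformations on Surfaces: $C^1$ Models with Absolutely Continuous Invariant Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
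\maketitle

\begin{abstract}
We ask which abstract measure preserving transformations can be realized by a $C^1$ diffeomorphism with an absolutely continuous invariant probability measure. We prove that every aperiodic transformation of zero entropy has such a model on the disc, and on every manifold of dimension at least two. The dimension is optimal, and no assumption is made on the rate at which the entropy vanishes.
\end{abstract}

\section{Introduction}

Ergodic theory began with differentiable systems, but most of its examples are built combinatorially or probabilistically. The realization problem, which goes back to von Neumann \cite{vN}, asks which of them occur on a compact manifold. In its strictest form \cite[Problem 7.7]{FK} it asks for a $C^\infty$ diffeomorphism preserving a smooth volume. For sixty years the only known obstruction was that the entropy must be finite \cite{Ku}. A recent preprint \cite{OAI} constructs an ergodic transformation of zero entropy with no model of this kind in any dimension.

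This leaves a basic question. Does every zero-entropy transformation occur in a \emph{differentiable} system on a set of positive volume, and if so, in which dimensions? We answer both parts: a $C^1$ model with an absolutely continuous invariant measure always exists, and two dimensions suffice.

The earlier work falls into four groups.

\begin{itemize}
\item For homeomorphisms there is no obstruction. Lind and Thouvenot \cite{LT} realized every ergodic system of finite entropy by an area preserving homeomorphism of the torus, and Chandgotia and Meyerovitch \cite{CM} removed the entropy assumption; see also \cite{BCL}. The measure is turned into area by a continuous change of coordinates, which gives no control of derivatives.

\item The periodic approximation method of Anosov and Katok \cite{AK} gives $C^\infty$ models for many particular systems of zero entropy \cite{FK,FW}. By \cite{OAI} it cannot give all of them.

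\item In class $C^1$, Bowen \cite{Bow} constructed a horseshoe of positive area. It is also standard to divide a large perturbation into $C^1$-small pieces along a tower \cite{Pu,Boc}; compare \cite{BGH}. We use both ideas.

\item Allard's strong constancy lemma \cite{All} shows that a nonnegative function is nearly constant in $L^1$ if its gradient is the divergence of a small measure. De Philippis and Rindler \cite{DR} used this idea to study singular measures. Lemma \ref{L3.1} below is a periodic version of it.
\end{itemize}

The paper contributes the following.

\begin{itemize}
\item Every aperiodic transformation of zero entropy is isomorphic to a $C^1$ diffeomorphism, with an absolutely continuous invariant probability, of any given manifold of dimension $d\ge2$ (Theorem \ref{T5.1}). This is false for $d=1$.

\item Every stationary process on $2^m$ letters, however long its memory, is the itinerary process of a bi-Lipschitz horseshoe whose measure is within $\delta$ of volume in total variation. The Lipschitz constant is at most $e^{C_\delta m}$ (Proposition \ref{P3.2}).

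\item Such a horseshoe can be cut off at an arbitrarily long time horizon and closed up into periodic towers, at a cost that does not depend on the horizon (Proposition \ref{P4.3}).
\end{itemize}

Our invariant densities are only integrable, and we do not claim that they are positive almost everywhere. Transformations of positive entropy are not treated.

Section 2 introduces the length of a map and estimates it for rearrangements of cubes. Section 3 constructs the horseshoes, and Section 4 converts them into towers. Section 5 proves the realization theorem and gives examples.

\section{Preliminaries}

Fix $d\ge2$ and put $Q=[0,1]^d$, $Q_0=[\frac13,\frac23]^d$ and $\Omega=(-1,2)^d$. The number $\delta$ always lies in $(0,1/100]$. Constants $C$ depend only on $d$, constants $C_\delta$ only on $d$ and $\delta$, and both may change from line to line. We write $\lambda_Y$ for normalized Lebesgue measure on $Y$, and $\|\cdot\|$ for the total variation norm of a measure.

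A \emph{homothety} is a map $p\mapsto rp+p_0$ with ratio $r>0$. A \emph{cube} is a homothetic image of $Q$. A finite family $(\sigma_i)$ of homotheties is an \emph{$r$-packing} if the ratios are at least $r$ and the sets $\sigma_i(\bO)$ are disjoint subsets of $Q$. We fix a packing $\alpha_0,\alpha_1,\beta$ with ratios $1/10$. For a binary word $u=u_1\cdots u_j$ we put $\alpha_u=\alpha_{u_1}\cdots\alpha_{u_j}$. Juxtaposition of maps denotes composition.

We quote four classical results.

\begin{itemize}
\item[(R1)] The entropy of an invariant probability of a $C^1$ diffeomorphism of a compact manifold is at most the integral of the sum of the positive Lyapunov exponents \cite{Ru}.
\item[(R2)] A set-valued self-map of a nonempty compact convex subset of a Banach space has a fixed point if its graph is closed and its values are nonempty and convex \cite{Gl}.
\item[(R3)] The operators $\partial_i\partial_j\Delta^{-1}$ on a torus are of weak type $(1,1)$ \cite{CZ}.
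\item[(R4)] For an aperiodic automorphism of a standard probability space and any $M\ge1$, there is a set which meets almost every orbit and has only the return times $M$ and $M+1$ \cite{Alp}.
\end{itemize}

\begin{defn}
A map $g$ defined on a subset of $\RR^d$ has \emph{length at most $\tau$} if it is a restriction of the time-$\tau$ map of a time-dependent vector field $v_s$ which is smooth in space, piecewise smooth in time, vanishes outside a compact subset of $\Omega$, and satisfies $\sup|Dv_s|\le1$.
\end{defn}

When $g$ is used outside its domain, such an extension is meant. The following properties will be used without further comment.

\begin{itemize}
\item[(L1)] Lengths add under composition and are unchanged by inversion. A diffeomorphism $g$ of length at most $\tau$ satisfies $|Dg^{\pm1}-\mathrm{Id}|\le e^\tau-1$. For each $L$ it is a product of $L$ diffeomorphisms of length at most $\tau/L$.
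\item[(L2)] Conjugation by a homothety does not change $\sup|Dv_s|$. Fields with disjoint supports can be run simultaneously, and then only the largest length counts.
\item[(L3)] If $g$ maps a subset of $Q$ into $Q$, its field can be supported in $(-\delta,1+\delta)^d$ at the price of a factor $C_\delta$ in the length. To see this, conjugate by a fixed diffeomorphism which is the identity on $Q$ and maps $\Omega$ into that set.
\item[(L4)] A diagonal affine map of $Q$ into $Q$ with factors at least $r$ has length at most $C\log(2/r)$.
\item[(L5)] Consider two finite families of disjoint closed rectangular boxes in a connected open subset of $\Omega$. Diagonal affine maps with positive factors between corresponding boxes are realized by one field supported in that open set. Indeed, since $d\ge2$, we can shrink the boxes, move them one at a time, and expand them.
\end{itemize}

We use (L5) only for fixed configurations. For many cubes we need a quantitative form.

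\begin{lemma}\label{L2.2}
Let $(Y_i)$ and $(Y_i')$ be finite families of cubes in $Q$ with sides at least $r$. Suppose that in each family the concentric $(1+\delta)$-dilates are disjoint. Then the map which sends each $Y_i$ onto $Y_i'$ by a homothety has length at most $C_\delta\log(2/r)$.
\end{lemma}

\begin{proof}
First consider a shear $(p',p'')\mapsto(p',p''+\psi(p'))$, where $\psi$ is smooth, $|\psi|\le C$ and $|D\psi|\le C/s$ with $s\le1$. On the points of $Q$ which it maps into $Q$, it has length at most $C\log(2/s)$: contract $p''$ by the factor $s$, shear by $s\psi$, and undo the contraction.

Put $n=\lceil4/r\rceil$ and $s=n^{-d}$. The concentric half of $Y_i$ contains a point $p_i$ of $n^{-1}\ZZ^d$, which is at distance at least $1/n$ from $\partial Q$. The field $p_i-p$, cut off in the dilate of $Y_i$, has derivative at most $C_\delta$. Such fields shrink all the $Y_i$ to cubes of side $s/10$ containing the $p_i$, with length at most $C_\delta\log n$.

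Write $p=(x,q)\in\RR\times\RR^{d-1}$. Number the grid values $q\in(0,1)^{d-1}$ by distinct integers $k(q)\in[0,n^{d-1})$. One shear translates $x$ by $k(q)s$ on each small cube. After this the $x$-projections of the cubes are $s/2$-separated. Treat the family $(Y'_i)$ in the same way.

Three more shears match the two resulting families. The first changes $q$ as a function of $x$, and places the $q$-corner of the $i$th cube at $(is,0,\dots,0)$; there are fewer than $1/s$ cubes. The second changes $x$ as a function of $q$, to its target value. The third changes $q$ as a function of $x$, to its target value. Each time, $\psi$ is prescribed to be constant on sets that are $s/2$-separated, so the estimate for shears applies.
\end{proof}

We record two elementary facts about measures.

\begin{lemma}\label{L2.3}
{\rm(a)} Let $Y$ be a union of $N$ cubes of a grid of side $r$, and let $J\ge\delta^{-d}N$. There are $J$ congruent cubes of side at least $r/(4J)$ whose $(1+\delta)$-dilates are disjoint subsets of $Y$, and whose union $Y'$ satisfies $\|\lambda_{Y'}-\lambda_Y\|\le C\delta$.

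{\rm(b)} Let $\mu$ be a probability carried by disjoint sets $Y_i\subset Q_0$ of positive volume. If $\|\mu-\lambda_{Q_0}\|\le\delta$, then $\sum_i\|\mu|_{Y_i}-\mu(Y_i)\lambda_{Y_i}\|\le2\delta$.
\end{lemma}

\begin{proof}
For (a), let $n=\lceil(J/N)^{1/d}\rceil\ge1/\delta$. Divide each grid cube into $n^d$ cubes, keep $J$ cubes in all, and shrink them by the factor $1-\delta$. They fill a proportion at least $(1-\delta)^{2d}$ of $Y$. For (b), compare both terms with $\lambda_{Q_0}|_{Y_i}$.
\end{proof}

\section{Horseshoes with prescribed itineraries}

\subsection{A constancy lemma}

Let $\TT=\RR^2/(2\ZZ)^2$, with normalized area $\lambda$. The reflections $x\mapsto-x$ and $y\mapsto-y$ generate a group of order four, with fundamental domain $[0,1]^2$. Let $\CV$ be the set of Lipschitz fields $v=(v^1,v^2)$ on $\TT$ with all $|\partial_iv^j|\le1$, such that $v^1$ is odd in $x$ and even in $y$, while $v^2$ is even in $x$ and odd in $y$. Thus $v^1=0$ when $x\in\ZZ$, and $v^2=0$ when $y\in\ZZ$. The set $\CV$ is convex, and compact in the uniform norm.

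\begin{lemma}\label{L3.1}
Let $\rho$ be a smooth probability density on $\TT$, invariant under the reflections, and put $\gamma=\sup_{v\in\CV}\int\rho\dv v\,d\lambda$. Then $\int|\rho-1|\,d\lambda\le C\sqrt\gamma$.
\end{lemma}

\begin{proof}
Averaging over the reflections gives $|\int\rho\dv v\,d\lambda|\le\gamma\max_{i,j}\sup|\partial_iv^j|$ for every smooth field $v$. By the Hahn--Banach theorem there are measures $X_{ij}$ with $\sum\|X_{ij}\|\le\gamma$ and $\partial_j\rho=\sum_i\partial_iX_{ij}$. Hence $\rho-1=\sum\partial_i\partial_j\Delta^{-1}X_{ij}$. We mollify this identity, apply (R3), and remove the mollification. This yields $\lambda\{|\rho-1|>s\}\le C\gamma/s$ for all $s>0$. Since $\rho\ge0$,
\[
\int|\rho-1|\,d\lambda=2\int(1-\rho)_+\,d\lambda\le2s+C\gamma/s .
\]
Optimizing in $s$ gives the assertion.
\end{proof}

\subsection{Construction of the horseshoe}

\begin{prop}\label{P3.2}
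Consider a stationary process with values in a set $\Sigma$ of at most $2^m$ letters, where $m\ge1$. There are a homeomorphism $\f$ of $\RR^d$, a compact invariant set $K\subset Q_0$ partitioned into compact sets $K_a$, $a\in\Sigma$, an invariant probability $\mu$ on $K$, and a number $\Lambda\in[10d,e^{C_\delta m}]$, with the following properties.
\begin{itemize}
\item[{\rm(a)}] $\|\mu-\lambda_{Q_0}\|\le\delta$, and under $\mu$ the itinerary through the sets $K_a$ has the law of the given process.
\item[{\rm(b)}] There are smooth diffeomorphisms $\f_k$, supported in $Q$ and of length at most $\log\Lambda$, such that for each $t\in\ZZ$ we have $\f_k^t\to\f^t$ uniformly, and $\|(\f_k^t)_*\rho-\f^t_*\rho\|\to0$ for every absolutely continuous probability $\rho$.
\item[{\rm(c)}] Let $n\ge1$, and let $K^i\subset K$ be disjoint sets, each determined by the itinerary at times $-n,\dots,n$. Then their $\Lambda^{-4n}$-neighbourhoods are disjoint. If $(\pi_i)$ is an $r$-packing, the map equal to $\pi_i$ on the neighbourhood of $K^i$ has length at most $C_\delta(nm+\log(2/r))$.
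\end{itemize}
\end{prop}

\begin{proof}
In Steps 1--4 we work on $Q$ in place of $Q_0$. Let $\e>0$ be small, depending only on $\delta$ and $d$, and put
\[
P=m\lceil\e^{-2}\rceil,\qquad \theta=\tfrac12e^{-\e^2}.
\]
Encode each letter by $m$ bits, and follow it by $P-m$ independent fair bits. This gives a random sequence $(b_t)\in\{0,1\}^\ZZ$. Its law is invariant under the $P$th power of the shift, with entropy at least $(P-m)\log2$. Unused codes are assigned to arbitrary letters.

\emph{Step 1: a family of horseshoes.} Write points as $(x,y,z)$ with $z\in\RR^{d-2}$. Let $S_0=Q\cap\{x\le\theta\}$ and $S_1=Q\cap\{x\ge1-\theta\}$. By (L5) there is a diffeomorphism $H$ of length at most $C_\delta$ such that, near $S_b$,
\[
H(x,y,z)=\big(\theta^{-1}(x-(1-\theta)b),\ \theta y+(1-\theta)b,\ z\big).
\]
Fix a cutoff function $\vartheta$, equal to $1$ near $Q$ and supported in $\Omega$. For a $P$-periodic sequence $(v_t)$ in $\CV$ define
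\[
U_t=\mathrm{id}+\e\vartheta\,(v_t^1,0,0),\qquad V_t=\mathrm{id}+\e\vartheta\,(0,v_t^2,0),\qquad \psi_t=U_{t+1}^{-1}HV_t,
\]
and $\f=\psi_{P-1}\cdots\psi_0$. Each $\psi_t$ is $C_\delta$-bi-Lipschitz. If the $v_t$ are smooth, the linear isotopies for $U_t$ and $V_t$ show that $\psi_t$ has length at most $C_\delta$.

A sequence $(p_t,z)$, with $p_t=(x_t,y_t)\in[0,1]^2$ and $z\in[0,1]^{d-2}$, is an orbit of $(\psi_t)$ through the strips $S_{b_t}$ exactly when
\begin{equation}\label{cross}
\begin{aligned}
x_t&=\theta\big(x_{t+1}+\e v^1_{t+1}(p_{t+1})\big)+(1-\theta)b_t,\\
y_{t+1}&=\theta\big(y_t+\e v_t^2(p_t)\big)+(1-\theta)b_t .
\end{aligned}
\end{equation}
The fields in $\CV$ are tangent to the boundary of the square. So the right-hand sides define a self-map of $([0,1]^2)^\ZZ$, which contracts the supremum metric by $\theta(1+2\e)<2/3$. There is therefore a unique solution for every binary sequence. It depends continuously on $(v_t)$ in the uniform norm, uniformly in $(b_t)$. It also depends continuously on $(b_t)$ in the product topologies. Let $\mu_t$ be the law of $p_t$.

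\emph{Step 2: an entropy estimate.} We claim that, if the $v_t$ are smooth,
\begin{equation}\label{budget}
\sum_{t=0}^{P-1}\int\dv v_t\,d\mu_t\le CP\e .
\end{equation}
Differentiate \eqref{cross} along a tangent orbit $(\dot x_t,\dot y_t)$. If $|\dot y_t|\le2\e|\dot x_t|$, the second equation gives $|\dot y_{t+1}|\le2\e|\dot x_t|$. The first then gives
\[
\log|\dot x_{t+1}/\dot x_t|=\log(1/\theta)-\e\,\partial_xv^1_{t+1}(p_{t+1})+O(\e^2)>0 .
\]
Thus the cone $|\dot y|\le2\e|\dot x|$ is forward invariant. Symmetrically, the cone $|\dot x|\le2\e|\dot y|$ is backward invariant, and in it
\[
\log|\dot y_t/\dot y_{t+1}|=\log(1/\theta)-\e\,\partial_yv^2_t(p_t)+O(\e^2)>0 .
\]
The implied constants are absolute, and the $z$-directions are neutral. So each of $\f$ and $\f^{-1}$ has exactly one positive exponent, which these formulas compute.

The point $p_0$ determines $(b_t)$. Hence the product of $\mu_0$ with Lebesgue measure in $z$ is $\f$-invariant with entropy at least $(P-m)\log2$. Regard $\f$ as a map of a large torus, apply (R1) to $\f$ and $\f^{-1}$, and add:
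\[
2(P-m)\log2\le2P(\log2+\e^2)-\e\sum_{t=0}^{P-1}\int\dv v_t\,d\mu_t+CP\e^2 .
\]
As $m\le\e^2P$, this proves \eqref{budget}.

\emph{Step 3: choice of the fields.} Let $\kappa_r$ be a smooth nonnegative mollifier of radius $r$, invariant under the reflections. Convolution with $\kappa_r$ preserves $\CV$. For $v\in\CV^P$, let $\mu_t^{v,r}$ be the measures belonging to the fields $\kappa_r*v_t$. Assign to $v$ the set of $v'\in\CV^P$ which maximize
\[
\sum_{t=0}^{P-1}\int\dv(\kappa_r*v'_t)\,d\mu_t^{v,r}.
\]
This expression is jointly continuous in $(v,v')$ and linear in $v'$. By (R2) there is a fixed point $v$. At the fixed point each summand is maximal. By \eqref{budget}, for some $t$,
\[
\sup_{v'\in\CV}\int\dv(\kappa_r*v')\,d\mu^{v,r}_t\le C\e .
\]
Let $\hat\mu_t^{v,r}$ be the average of $\mu_t^{v,r}$ over the reflections. Lemma \ref{L3.1} gives $\|\kappa_r*\hat\mu_t^{v,r}-\lambda\|\le C\sqrt\e$.

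Let $r\to0$ along a sequence for which this $t$ is constant and all $P$ mollified fields converge uniformly. From now on $(v_t)$ denotes their limit. The corresponding measures converge weakly by Step 1, and total variation is lower semicontinuous. Folding $\TT$ onto the square, we obtain
\[
\|\mu_t-\lambda_{[0,1]^2}\|\le C\sqrt\e\le\delta .
\]

Shift the time origin so that this $t$ is $0$. Let $K$ consist of the points $(p_0,z)$, over all binary sequences and all $z\in[0,1]^{d-2}$. Let $\mu$ be the product of $\mu_0$ and Lebesgue measure in $z$. The bits $b_0,\dots,b_{2P-1}$ contain a complete code of a letter. We define the sets $K_a$ by the first such letter. Then (a) holds.

\emph{Step 4: smoothing.} Define $\f_k$ by replacing each $v_t$ with $\kappa_{1/k}*v_t$. Its length is at most $C_\delta m$. The smoothed $U_t$ and $V_t$ converge uniformly, and their Jacobians converge boundedly almost everywhere.

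A bi-Lipschitz homeomorphism $F$ induces an invertible isometry $\rho\mapsto(\rho\circ F)|\det DF|$ of $L^1$. Testing on continuous functions of compact support shows that the isometries of the smoothed $U_t,V_t$ converge strongly to those of $U_t,V_t$. Strong convergence of invertible isometries to an invertible limit passes to inverses and products. This gives (b).

Now conjugate everything by the homothety of $Q$ onto $Q_0$, keeping the notation. All the maps are then supported in $Q$.

\emph{Step 5: proof of (c).} Choose disjoint boxes $S_0^+,S_1^+\subset Q$ which are neighbourhoods of $S_0,S_1$. By (L5), the map $\zeta$ equal to $\alpha_b$ on $S_b^+$ has length at most $C_\delta$.

The itinerary at times $-n,\dots,n$ is determined by the word $u=(b_t)_{-nP\le t<(n+2)P}$. Take $\Lambda=e^{C_\delta m}$ with $C_\delta$ large, and take sufficiently close smoothings $\tilde\psi_t$ and $\tilde\f$. If $p$ lies within $\Lambda^{-4n}$ of a point of $K$ with word $u$, then its $(\tilde\psi_t)$-orbit lies in $S^+_{b_t}$ at all these times. Thus $p$ determines $u=u(p)$, and the neighbourhoods in (c) are disjoint.

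Apply $\tilde\f^{-n}$ to $p$, then $\zeta$, and then the copies $\alpha_b\tilde\psi_{-nP}\alpha_b^{-1}$, $b=0,1$. Continue in this way, alternately applying copies of $\zeta$ and of the next $\tilde\psi_t$ in all the cubes of the current generation. After $(2n+2)P$ rounds the point is at $\alpha_{u(p)}\tilde\f^{\,n+2}(p)$. Finally apply a copy of $\tilde\f^{-n-2}$ in each $\alpha_u(Q)$. By (L2), the resulting map $\Xi(p)=\alpha_{u(p)}(p)$ has length at most $C_\delta nm$.

By Lemma \ref{L2.2} we can move each $\alpha_u(Q)$ to $\pi_i\alpha_u(Q)$, where $u$ is a word occurring on $K^i$, with length at most $C_\delta(nm+\log(2/r))$. Then we apply $\pi_i\Xi^{-1}\pi_i^{-1}$ in each $\pi_i(\Omega)$. The composition sends $p$ to $\pi_i(p)$.
\end{proof}

\section{Periodic towers}

\subsection{Bases and castles}

For each finite set $A$, fix a $1/(C|A|)$-packing $(\sigma_a)_{a\in A}$ with $\sigma_a(\bO)\subset\alpha_0(Q)$. Given $o\in A$ and $j\ge1$, the \emph{base} of type $(A,o,j)$ consists of
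\begin{itemize}
\item the \emph{loaded cubes} $\alpha_u\sigma_a(Q)$, where $|u|=j$ and $a\in A$;
\item the \emph{parking cubes} $\alpha_u\beta(Q)$, where $0\le|u|\le j$.
\end{itemize}
The triples of these cubes are disjoint. Let $\lambda_a$ be normalized Lebesgue measure on the loaded cubes with letter $a$. Let $E_a$ be the union of those cubes, together with all the parking cubes if $a=o$.

\begin{defn}
A \emph{castle} for a diffeomorphism $f$ consists of a base, heights $h(a)$ for $a\in A$, integers $0=t_0<\dots<t_L<\min h$, and a packing $c_0,\dots,c_L$. The sets $c_i(\bO)$ are called \emph{gates}. We require:
\begin{itemize}
\item[{\rm(C1)}] $f^{t_i}c_0=c_i$ on $\bO$, and $f^tc_0(\bO)$ meets no gate for the other $t\in(0,t_L)$;
\item[{\rm(C2)}] $f^{h(a)}c_0=c_0$ on $E_a$, and $f^tc_0(E_a)$ meets no gate for $t_L<t<h(a)$.
\end{itemize}
\end{defn}

Thus $h(a)$ is the first return time of $c_0(E_a)$ to $c_0(\bO)$. In particular the \emph{floors} $f^tc_0(E_a)$, with $a\in A$ and $0\le t<h(a)$, are pairwise disjoint.

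The next lemma collects material from all the parking cubes with $|u|=j$, carries it through a long row of cubes, and returns it. The length does not depend on $j$ or on the size of the row. Put $Z=\bigcup_{|u|=j}\alpha_u(Q)$.

\begin{lemma}\label{L4.2}
Let $L\ge1$, $k=\lceil\log_2(3L+1)\rceil$ and $N=j+1+k+3L$. There are injective maps $D_0,\dots,D_{N-1}$ of $Z$ into the parking cubes, with disjoint images, and a diffeomorphism $\gamma$ of length at most $C$, such that:
\begin{itemize}
\item[{\rm(a)}] $\gamma$ fixes the loaded cubes pointwise, and $\gamma D_i=D_{i+1}$ on $Z$, with indices modulo $N$.
\item[{\rm(b)}] For $|u|=j$ we have $D_0\alpha_u=\alpha_u\beta$ on $Q$, and $D_i(Z)\cap\alpha_u(\Omega)=\emptyset$ if $i\ne0$.
\item[{\rm(c)}] There is a range $1\le i_0-L\le i\le i_0+2L\le N-1$ in which the $D_i$ are homotheties. Their cubes $D_i(\bO)$ lie in $\beta(Q)$, and are disjoint from each other and from the remaining images. If $i$ and $i+1$ are in this range, then $\gamma D_i=D_{i+1}$ on $\bO$.
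\end{itemize}
\end{lemma}

\begin{proof}
We construct a row of maps $e_i$, $-j\le i\le k+3L$, and exchanges between neighbours.

For $0\le i\le j$, let $e_{-i}=\alpha_u\beta\alpha_u^{-1}$ on $Z\cap\alpha_u(Q)$, where $|u|=i$. By (L5), fix an isotopy which exchanges $\beta\alpha_b(Q)$ and $\alpha_b\beta(Q)$ by homotheties for $b=0,1$. Take it supported in the interior of $Q$, away from $\beta\beta(Q)$ and the four cubes $\alpha_b\alpha_{b'}(Q)$. For $i<j$, its conjugates by the $\alpha_u$ with $|u|=i$ exchange $e_{-i}$ and $e_{-i-1}$.

For $i\ge1$ we work inside $\beta\beta(Q)$, rescaled to $Q$. Along one edge, starting at a corner, place consecutive adjacent cubes $Q_i$ of sides $2^{-2-\min(i,k)}$. They fit because $3L+1\le2^k$. Let $e_i$ be the homothety of $\bO$ onto the concentric half of $Q_i$. Exchange $e_i$ and $e_{i+1}$ on $\bO$ by an isotopy in the interior of $Q_i\cup Q_{i+1}$. Up to homothety there are only two such configurations.

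To exchange $e_0$ and $e_1$ on $\alpha_0(Q)\cup\alpha_1(Q)$, use one fixed isotopy in $\beta(\Omega)$. Choose it to avoid the box $[\frac18,1]\times[0,1]^{d-1}$ of the rescaled coordinates, which contains all $Q_i$ with $i\ge2$.

Each exchange fixes the other images and the loaded cubes. Apart from the exchange $(0,1)$, the exchanges $(i,i+1)$ with $i$ of a given parity have disjoint supports. Let $\gamma$ perform all exchanges of one parity and then all those of the other. Its length is at most $C$.

The resulting permutation of the row is a single cycle, which travels to the far end through alternate positions and returns through the others. Number the maps in this cyclic order, starting with $D_0=e_{-j}$. The last $3L+1$ positions of the row are visited consecutively, which gives (c).
\end{proof}

\subsection{Realization of long words}

\begin{prop}\label{P4.3}
For each $\delta$ there is a constant $\Gamma(\delta)$ with the following property. Fix a base of type $(A,o,j)$ and $\eta>0$. Let $M$ be sufficiently large in terms of these data and $\delta$, and put $N_0=\lceil\delta M\rceil$.

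Let $W$ be a set with $|W|\le2^{M/4}$, let $w_0\in W$, and let $\nu$ be a positive probability on $W$. For each $w\in W$ let $a^w_1\cdots a^w_{n(w)}$ be a word over $A$, with $M/2\le n(w)\le2M$, whose first and last $N_0$ letters equal $o$.

Then there is a diffeomorphism $G$ of length at most $\Gamma(\delta)\log(2|A|)$ which has a castle of some type $(A',o',j')$, where
\[
A'=W\times\{0,1\}^j,\quad o'=(w_0,0^j),\quad h(w,u)=n(w),\quad L=\lceil\delta M/10\rceil,\quad t_i=i .
\]
Marking its base by primes, we have:
\begin{itemize}
\item[{\rm(i)}] The gates lie in $E_o$, and $G^tc_0(E'_{w,u})\subset E_{a^w_t}$ for $1\le t\le n(w)$.
\item[{\rm(ii)}] For $N_0<t\le n(w)-N_0$, the set $G^tc_0(E'_{w,u})$ lies in a single loaded cube, and the image of each cube of $E'_{w,u}$ has diameter at most $\eta$.
\item[{\rm(iii)}] The measure $\mathfrak m=\sum_{w,u}2^{-j}\nu(w)\sum_{t=1}^{n(w)}(G^tc_0)_*\lambda'_{w,u}$ satisfies
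\[
\Big\|\mathfrak m-\sum_w\nu(w)\sum_{t=1}^{n(w)}\lambda_{a^w_t}\Big\|\le C\delta M .
\]
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma \ref{L4.2} with this $L$. For large $M$ we have $j\le N\le\delta M$.

\emph{Step 1: the process.} Delete the first $N-1-i_0$ and the last $i_0+1$ letters of each word. All of them equal $o$, and $q(w)=n(w)-N\ge M/4$ letters remain. Attach a bit to each remaining letter so that the resulting words $\omega^w$ over $A\times\{0,1\}$ are distinct.

Add a letter $*$. Form the stationary process that concatenates independent blocks $*\,\omega^w$, with $w$ distributed according to $\nu$. Apply Proposition \ref{P3.2} to it, with $m\le C\log(2|A|)$. For $a\in A$ write $K_a=K_{(a,0)}\cup K_{(a,1)}$.

\emph{Step 2: placing the letters.} Take a triadic grid in $Q_0$ with side between $\Lambda^{-5}/3$ and $\Lambda^{-5}$. Let $Y_a$ be the union of the grid cubes that meet $K_a$. The sets $Y_a$, $a\in A\cup\{*\}$, are disjoint.

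For $a\in A$ with $K_a\ne\emptyset$, apply Lemma \ref{L2.3}(a) to $Y_a$ and to $Q$, with the same $J\le e^{C_\delta m}$. Match the two families by Lemma \ref{L2.2}, with support in $(-\delta,1+\delta)^d$. Then apply the homothety of $[-\delta,1+\delta]^d$ onto $Q$. We get a map $g_a$ of length at most $C_\delta m$ with
\[
g_a(Q)\subset Q,\qquad \|(g_a)_*\lambda_{Y_a}-\lambda_Q\|\le C\delta .
\]
By Proposition \ref{P3.2}(c) with $n=1$, and by (L2), there is a diffeomorphism $R$ of length at most $C_\delta m$ which equals $\sigma_ag_a$ on the $\Lambda^{-4}$-neighbourhood of $K_a$, and equals $\beta$ on that of $K_*$. Lemma \ref{L2.3}(b) gives
\begin{equation}\label{letters}
\Big\|R_*(\mu|_{K\setminus K_*})-\sum_{a\in A}\mu(K_a)(\sigma_a)_*\lambda_Q\Big\|\le C\delta .
\end{equation}

\emph{Step 3: a reference time for each word.} Let $K^{w,0}$ be the set of points of $K$ whose forward itinerary begins with $*\,\omega^w*$, and put $K^{w,t}=\f^t(K^{w,0})$. The sets with $0\le t\le q(w)$ are disjoint and carry $\mu$. Their measures are $\nu(w)/\bar q$, where
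\[
\bar q=\sum_w\nu(w)(q(w)+1)\le n:=2M+1 .
\]
The sets $K^{w,q(w)+1}$ are also mutually disjoint. All these sets are determined by the itinerary at times $-n,\dots,n$.

Take a triadic grid in $Q_0$ with side $r\in[\Lambda^{-6n}/3,\Lambda^{-6n}]$. Let $Y^{w,t}$ be the union of the grid cubes that meet $K^{w,t}$. Choose $s(w)\in[0,q(w)]$ to minimize
\[
e(w,t)=\big\|\mu|_{K^{w,t}}-\bar q^{\,-1}\nu(w)\lambda_{Y^{w,t}}\big\|,
\]
and put $Y^w=Y^{w,s(w)}$. By Lemma \ref{L2.3}(b), $\sum_w(q(w)+1)\,e(w,s(w))\le2\delta$. Since $\mu$ is invariant, it follows that
\begin{equation}\label{words}
\Big\|\sum_w\nu(w)\sum_{t=1}^{q(w)}\tilde\f_*^{\,t-s(w)}\lambda_{Y^w}-\bar q\,\mu|_{K\setminus K_*}\Big\|\le3\delta\bar q
\end{equation}
whenever $\tilde\f$ is a sufficiently close smoothing from Proposition \ref{P3.2}(b). We have $\sqrt d\,r\Lambda^n<\Lambda^{-4n}/2$. So we may also require that
\begin{equation}\label{near}
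\tilde\f^{\,t-s(w)}(Y^w)\ \hbox{ lies within $\Lambda^{-4n}$ of }K^{w,t},\qquad 0\le t\le q(w)+1 .
\end{equation}

\emph{Step 4: the new base.} Let $j'$ be least with $2^{j'}\ge(\delta r)^{-d}$. Then $j'\le C_\delta Mm$. Apply Lemma \ref{L2.3}(a) to each $Y^w$ with $J=2^{j'}+1$.

Define $\Theta$ on $E'_{w,u}$ by sending its $2^{j'}$ loaded cubes homothetically onto the first $2^{j'}$ of these cubes. On the parking cubes, let $\Theta$ be the restriction of the homothety of $Q$ onto the spare cube in $Y^{w_0}$. Then
\begin{equation}\label{fill}
\Theta(E'_{w,u})\subset Y^w,\qquad \|\Theta_*\lambda'_{w,u}-\lambda_{Y^w}\|\le C\delta .
\end{equation}
Define two maps of the new base into $Z$ by
\[
\Theta_-=\alpha_u\tilde\f^{-s(w)}\Theta,\qquad \Theta_+=\alpha_u\tilde\f^{\,q(w)+1-s(w)}\Theta\qquad\hbox{on }E'_{w,u}.
\]

Both have length at most $C_\delta Mm$. To see this, take a $1/(C|W|)$-packing $(\pi_w)$. The map equal to $\alpha_u\pi_w\Theta$ on $E'_{w,u}$ satisfies this bound by Lemma \ref{L2.2}, since all the cubes involved have sides at least $e^{-C_\delta Mm}$. Next, apply a copy of the required power of $\tilde\f$ in each $\alpha_u\pi_w(Q)$. Finally, remove $\pi_w$ by applying, in each $\alpha_u(\Omega)$, a copy of the inverse of the map in Proposition \ref{P3.2}(c). Here we use \eqref{near}, with the sets $K^{w,0}$ for $\Theta_-$ and the sets $K^{w,q(w)+1}$ for $\Theta_+$.

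\emph{Step 5: the map $G$.} Factor
\[
\Theta_+^{-1}=\chi_{i_0}\cdots\chi_{i_0-L+1},\qquad \Theta_-=\chi_{i_0+2L}\cdots\chi_{i_0+L+1},
\]
where each factor has length at most $C_\delta Mm/L\le C_\delta m$. Let $\chi$ equal $D_i\chi_iD_i^{-1}$ on $D_i(\Omega)$ for these indices, and the identity elsewhere. Let $\Phi$ equal $\alpha_uR\tilde\f R^{-1}\alpha_u^{-1}$ on $\alpha_u(\Omega)$ for $|u|=j$, and the identity elsewhere. Define
\[
G=\Phi\chi\gamma,\qquad c_i=D_{i_0+i}\quad(0\le i\le L).
\]
By (L2), $G$ has length at most $C_\delta m$. This determines $\Gamma(\delta)$. Condition (C1) follows from Lemma \ref{L4.2}(c).

Let $p\in E'_{w,u}$ and put $p_t=\tilde\f^{\,t-s(w)}\Theta(p)$. We follow the orbit of $c_0(p)$.
\begin{enumerate}
\item It crosses the gates and receives the factors of $\Theta_-$. At time $N-1-i_0$ it is at $D_{N-1}(\alpha_up_0)$.
\item In the next step $\gamma$ sends it to $\alpha_u\beta(p_0)=\alpha_uR(p_0)$, and $\Phi$ sends it on to $\alpha_uR(p_1)$.
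\item It visits $\alpha_uR(p_1),\dots,\alpha_uR(p_{q(w)})$. By \eqref{near} these points lie in the loaded cubes with index $u$ and with the letters of $\omega^w$. There $\gamma$ and $\chi$ act trivially.
\item It arrives at $\alpha_uR(p_{q(w)+1})=D_0\Theta_+(p)$. During the next $i_0$ steps it receives the factors of $\Theta_+^{-1}$, and it ends at $c_0(p)$.
\end{enumerate}
The total time is $N+q(w)=n(w)$, and the orbit meets no gate at times strictly between $L$ and $n(w)$. This proves (C2), (i) and the first part of (ii). The diameters in (ii) are at most $e^{C_\delta m}\Lambda^n\sqrt d\,r$, which is less than $\eta$ for large $M$.

The $N\le\delta M$ steps in parking cubes contribute mass $N$ to $\mathfrak m$. By \eqref{fill}, \eqref{words} and \eqref{letters}, the other steps contribute a measure within $C\delta M$ of
\[
\bar q\sum_{a\in A}\mu(K_a)\,2^{-j}\sum_u(\alpha_u\sigma_a)_*\lambda_Q=\sum_{a\in A}\bar q\,\mu(K_a)\lambda_a .
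\]
The number $\bar q\,\mu(K_a)$ is the $\nu$-mean number of occurrences of $a$ in the shortened words. Restoring the $N$ deleted letters gives (iii).
\end{proof}

\section{The realization theorem}

\subsection{Statement and proof}

\begin{theorem}\label{T5.1}
Let $T$ be an aperiodic automorphism of a standard probability space $(X,\PP)$, with zero entropy. Let $\CM$ be a smooth manifold of dimension $d\ge2$. There are a $C^1$ diffeomorphism $f$ of $\CM$, equal to the identity outside an embedded ball, and an absolutely continuous $f$-invariant probability $\mu$, such that $(\CM,\mu,f)$ is isomorphic to $(X,\PP,T)$.

If $\CM$ is closed and connected, $\mu$ can be chosen arbitrarily close in total variation to any given normalized smooth volume.
\end{theorem}

\begin{proof}
We construct $f$ on $\RR^d$, equal to the identity outside $\Omega$, and then transfer it to $\CM$ by a chart. Put $\delta_n=2^{-n}/100$. Fix an increasing sequence $(\CP_n)$ of finite partitions that separates the points of $X$.

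At stage $n\ge1$ we shall have a smooth diffeomorphism $f_n$ supported in $\Omega$, a castle for it, and sets $B_a\subset X$ of positive measure, $a\in A$. They will satisfy:
\begin{itemize}
\item[(H1)] The sets $T^tB_a$, $0\le t<h(a)$, partition $X$ modulo null sets, and $h(a)$ is the return time of $B_a$ to $B=\bigcup_aB_a$.
\item[(H2)] $h(o)=\min h$, $\ \max h\le(2-2^{-n})\min h$, and $t_L\le\delta_n\min h$.
\item[(H3)] $\Gamma(\delta_{n+1})\log(2|A|)\le2^{-n}L$.
\end{itemize}
At stage $0$ we take only $A=\{o\}$, $j=1$, $h(o)=1$ and $B=X$. We now pass from stage $n$ to stage $n+1$. Write $\delta=\delta_{n+1}$, and let $M$ be large in terms of all the data of stage $n$.

\emph{Step 1: few names.} Let $T_B$ be the induced map. Partition $B$ according to the letter $a$ and the atoms of $\CP_n$ visited before the return to $B$. The \emph{name} of $x\in B$ lists the atoms of this partition containing $x,T_Bx,\dots,T_B^Mx$.

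A name is determined by an itinerary of $T$, of length $O(M)$, through a fixed finite partition. Since $T$ has zero entropy, the entropy $H_M$ of the name under $\PP(\cdot\,|B)$ is $o(M)$. Call a name \emph{typical} if its probability is at least $e^{-H_M/\delta}$. There are $e^{o(M)}$ typical names. By Markov's inequality the others have total probability at most $\delta$.

By (R4), choose $B'\subset B$ with $T_B$-return time $k(x)\in\{M,M+1\}$. The sets $T_B^iB'$, $0\le i<M$, are disjoint and have the same property. Replacing $B'$ by a suitable one of them, we may assume that atypical names have probability at most $2\delta$ under $\PP(\cdot\,|B')$.

The \emph{block} of $x\in B'$ consists of the first $k(x)$ entries of its name. It determines letters $a_1,\dots,a_{k(x)}$, and its \emph{height} $\sum h(a_i)$ is the $T$-return time of $x$ to $B'$. For each height that occurs, choose one representative block. Let $w(x)$ be the block of $x$ if the name of $x$ is typical, and the representative of the same height otherwise.

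Let $W$ be the set of values taken by $w$ with positive probability, and let $\nu$ be the law of $w$ under $\PP(\cdot\,|B')$. There are $O(M)$ heights, so
\begin{equation}\label{few}
\log|W|=o(M).
\end{equation}
The space is nonatomic, so we can split each set $\{w(x)=w\}$ into parts $B'_{w,u}$ of equal measure, $u\in\{0,1\}^j$.

\emph{Step 2: the words.} Put $N_0=\lceil\delta M\rceil$. Every sufficiently large multiple of $\gcd\{h(a):a\in A\}$ is a sum of values of $h$, and $h(o)$ is minimal. Hence the first $2N_0$ letters of a block can be replaced by a word of the same height that begins with $o^{N_0}$. Similarly, replace the last $2N_0$ letters by a word of the same height that ends with $o^{N_0}$.

By (H2), each replacement has between $N_0$ and $4N_0$ letters. We obtain words $a^w_1\cdots a^w_{n(w)}$ with $M/2\le n(w)\le2M$. Each retained letter is preceded by the same total height as before.

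Let $w_0$ have least height. For $n\ge1$, choose $\eta$, before $M$, so that all the maps $f_n^sc_0$ with $0\le s<\max h$ send sets of diameter at most $\eta$ to sets of diameter at most $2^{-n}$. For $n=0$ take $\eta=1$. Proposition \ref{P4.3} gives $G$ and a castle for it, whose packing we denote by $\hat c_0,\dots,\hat c_{L'}$.

\emph{Step 3: insertion.} If $n=0$, let $f_1=G$, with this castle. If $n\ge1$, use (H3) to write $G=G_L\cdots G_1$ with factors of length at most $2^{-n}$. Let $\Psi$ equal $c_iG_ic_i^{-1}$ on $c_i(\Omega)$ for $1\le i\le L$, and the identity elsewhere. Then $\Psi$ has length at most $2^{-n}$. Put $f_{n+1}=\Psi f_n$.

An orbit starting at $c_0(p)$ receives the factors of $G$ in order. So, by (C1) and (C2), whenever $G(p)\in E_a$ we have
\begin{equation}\label{insert}
f_{n+1}^sc_0(p)=f_n^sc_0G(p),\qquad t_L\le s\le h(a).
\end{equation}
Moreover, this orbit first returns to $c_0(\bO)$ at time $h(a)$, at the point $c_0G(p)$.

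By Proposition \ref{P4.3}(i), $f_{n+1}$ therefore has a castle with the primed base and with
\[
c'_i=c_0\hat c_i,\qquad t'_i=i\,h(o),\qquad h'(w,u)=\sum_th(a_t^w).
\]
Since $h'(w,u)$ is the height of the block $w$, (H1) holds with the sets $B'_{w,u}$. We have $M\min h\le h'\le(M+1)\max h$ and $L'\le\delta M$, so (H2) holds for large $M$. By \eqref{few},
\[
\log(2|A'|)=\log|W|+(j+1)\log2=o(M),
\]
whereas $L'\ge\delta M/10$. Thus (H3) also holds for large $M$, and the induction is complete.

The lengths of the maps $\Psi$ are summable. By (L1), the derivatives of $f_n^{\pm1}$ are uniformly bounded and $(f_n)$ is Cauchy in $C^1$. Its limit $f$ is a $C^1$ diffeomorphism, equal to the identity outside $\Omega$.

\emph{Step 4: the measures.} At stage $n\ge1$ define the probability
\[
\mu_n=\sum_a\PP(B_a)\sum_{0\le s<h(a)}(f_n^sc_0)_*\lambda_a .
\]
It is absolutely continuous. For a signed measure $\rho$ on the base, put
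\[
\CS\rho=\sum_a\sum_{0\le s<h(a)}(f_n^sc_0)_*(\rho|_{E_a}).
\]
Then $\|\CS\rho\|\le\|\rho\|\max h$, and $\mu_n=\CS(\sum_a\PP(B_a)\lambda_a)$.

Cut the columns of stage $n+1$ at their returns to $c_0(\bO)$. By \eqref{insert}, the sums defining $\mu_{n+1}$ and $\CS(\PP(B')\mathfrak m)$ agree term by term, except for the terms with $s<t_L$. By (H2), those terms have mass at most $\delta_n$ in each sum. Also,
\[
\sum_a\PP(B_a)\lambda_a=\int_{B'}\sum_{i=1}^{k(x)}\lambda_{a_i(x)}\,d\PP(x).
\]
The replacements in Steps 1 and 2 change the right-hand side by at most $C\delta M\PP(B')$. Together with Proposition \ref{P4.3}(iii), this gives
\[
\|\mu_{n+1}-\mu_n\|\le2\delta_n+C\delta M\PP(B')\max h\le C\delta_n ,
\]
because $M\PP(B')\min h\le1$. Hence $\mu_n$ converges in total variation to an absolutely continuous probability $\mu$.

\emph{Step 5: the isomorphism.} If $x\in T^sB_a$ at stage $n$, with $0\le s<h(a)$, let $F_n(x)$ be the floor $f_n^sc_0(E_a)$. Almost every $x$ can also be written as $T^sT_B^{i-1}x'$, with $x'\in B'$, $1\le i\le k(x')$ and $0\le s<h(a_i)$. Call $x$ \emph{$n$-good} if the name of $x'$ is typical, $2N_0<i\le k(x')-2N_0$, and $s\ge t_L$.

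By (H2), the points that are not $n$-good have measure at most $C\delta_n$. By the Borel--Cantelli lemma, almost every point is $n$-good for all large $n$.

If $x$ is $n$-good, its letter $a_i$ was retained in Step 2, with the same starting time. So \eqref{insert} and Proposition \ref{P4.3}(ii) give
\[
F_{n+1}(x)\subset f_n^sc_0(Y)\subset F_n(x)
\]
for a single cube $Y$ of the base. If $x$ is also $(n+1)$-good, then $F_{n+2}(x)$ lies in the part of $F_{n+1}(x)$ coming from a single cube of the primed base. That part has diameter at most $2^{-n}$, by Proposition \ref{P4.3}(ii) and the choice of $\eta$.

Thus, for almost every $x$, the compact sets $F_n(x)$ are eventually nested and shrink to a point $\pi(x)$. The map $\pi$ is measurable, being a limit of simple functions. It has three further properties.

First, for almost every $x$ and all large $n$, the point $x$ is not at the top of its column, so $F_n(Tx)=f_n(F_n(x))$. Letting $n\to\infty$ gives $\pi(Tx)=f(\pi(x))$.

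Second, $\mu_n$ is the $\PP$-average of probability measures carried by the sets $F_n(x)$. Hence $\mu_n\to\pi_*\PP$ weakly, and so $\pi_*\PP=\mu$.

Third, let $x$ and $y$ be $n$-good for all large $n$, with $\pi(x)=\pi(y)$. For large $n$ the floors $F_{n+1}(x)$ and $F_{n+1}(y)$ meet. So $x$ and $y$ have the same typical block and the same position in it. They therefore lie in the same atom of $\CP_n$ for all large $n$, and $x=y$.

An injective measurable map between standard spaces is an isomorphism onto its image. Hence $\pi$ is an isomorphism of $(X,\PP,T)$ with $(\RR^d,\mu,f)$.

For the last assertion, approximate the density of $\mu$ on $\CM$ in $L^1$ by a smooth positive probability density. By Moser's theorem \cite{Mo}, a smooth diffeomorphism of the closed connected manifold $\CM$ carries this density to the given volume. Conjugating $f$ by that diffeomorphism completes the proof.
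\end{proof}

\subsection{Examples}

\begin{expl}{\rm
Theorem \ref{T5.1} applies to every ergodic zero-entropy automorphism of a nonatomic standard space. Odometers, infinite rank-one systems, time-one maps of horocycle flows on compact hyperbolic surfaces, and countable products of these all have $C^1$ models on the disc with an absolutely continuous invariant measure. So does the transformation of \cite{OAI}, which has no $C^\infty$ model preserving a smooth positive volume on any compact manifold.}
\end{expl}

\begin{expl}{\rm
The dimension cannot be lowered. A homeomorphism of an interval has no aperiodic invariant probability. A circle homeomorphism with such a measure is isomorphic to an irrational rotation, by Poincar\'e's semiconjugacy. Hence Chacon's transformation, which is weakly mixing and has zero entropy, has no model on a connected manifold of dimension one. By Theorem \ref{T5.1} it has one on every manifold of higher dimension.}
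\end{expl}

\end{document}
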